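\documentclass[11pt]{amsart}
\usepackage{latexsym,amsmath,amssymb}

\newcommand{\eproof}{\mbox{\ }\hfill $\Box$ \par \vskip 10pt}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\wt}{\widetilde}
\newcommand{\mc}{\mathcal}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Sabine's law for boundary damping]{Sabine's law for the eigenvalues of the wave equation with boundary damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the complex eigenfrequencies of the wave equation in a bounded domain with absorbing walls, without any convexity assumption. We prove that they obey the Weyl law and that their mean decay rate is given by the logarithmic reverberation formula of room acoustics, already in frequency windows $[r,r+r^{1/3+\epsilon}]$. If the billiard flow is ergodic, almost all modes decay at this rate. The proofs are based on a weighted approximation of the Dirichlet-to-Neumann map in the glancing region.
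\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\Omega\subset{\bf R}^d$, $d\ge 2$, be a bounded, connected Lipschitz domain with a piecewise $C^\infty$ boundary $\Gamma$ and outer unit normal $\nu$. Let $a\ge 0$ be a $C^\infty$ function on $\Gamma$ whose support is a compact subset of the smooth part of $\Gamma$. We assume throughout that
\begin{equation}\label{eq:1.1}
a(x)\neq 1\quad\mbox{for all}\quad x\in\Gamma.
\end{equation}
The wave equation in $\Omega$ with the boundary condition $\partial_\nu u+a\partial_tu=0$ describes sound in a room whose walls have admittance $a$. Its modes $e^{i\lambda t}u(x)$ are given by the non-trivial solutions of
\begin{equation}\label{eq:1.2}
\left\{
\begin{array}{lll}
(\Delta+\lambda^2)u=0&\mbox{in}&\Omega,\\
\partial_\nu u+i\lambda au=0&\mbox{on}&\Gamma.
\end{array}
\right.
\end{equation}
The corresponding numbers $\lambda$ will be called eigenvalues. They form a discrete subset of $\{\im\lambda\ge0\}$, invariant under $\lambda\mapsto-\overline\lambda$. We denote by $\lambda_j=\sigma_j+i\tau_j$ the non-zero eigenvalues with $0\le\arg\lambda\le\pi/4$, repeated according to the algebraic multiplicity of $i\lambda_j$ for the generator of the wave semigroup. Thus $\sigma_j$ is the frequency and $\tau_j$ the decay rate of a mode. Put
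$${\mc N}(r)=\#\{j:\sigma_j\le r\}.$$

A plane wave meeting the wall with tangential momentum $\xi'$ is reflected with the coefficient
$$\Theta(x',\xi')=\frac{\sqrt{1-|\xi'|^2}-a(x')}{\sqrt{1-|\xi'|^2}+a(x')},\quad (x',\xi')\in B^*\Gamma:=\{|\xi'|<1\}\subset T^*\Gamma.$$
Averaging the loss $\log(1/|\Theta|)$ over all rays leads to the decay rate
\begin{equation}\label{eq:1.3}
\gamma_*=\frac{{\mc I}}{|{\bf S}^{d-1}|\,|\Omega|},\qquad {\mc I}=\int_{B^*\Gamma}\log\frac{1}{|\Theta|}\,dx'd\xi'<\infty.
\end{equation}
When $d=3$ this reads
$$\gamma_*=\frac{1}{2|\Omega|}\int_\Gamma\left(a+\frac{1-a^2}{2}\log\left|\frac{1+a}{1-a}\right|\right)dx'.$$
Formula (\ref{eq:1.3}) is Sabine's reverberation law, in the logarithmic form going back to Eyring \cite{E} and Millington \cite{Mi}. It is derived by arguing with rays; see \cite{MB} for the wave theory of rectangular rooms and \cite{J} for the role of ergodicity. The purpose of this paper is to prove that it governs the true eigenvalues of (\ref{eq:1.2}).

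For the wave equation with interior damping on a manifold without boundary the analogous problem was solved by Sj\"ostrand \cite{S}. He showed that the mean decay rate equals the mean of the damping, and that almost all decay rates are close to this value if the geodesic flow is ergodic. There the damping is a lower order perturbation. In (\ref{eq:1.2}) it is of principal order, and $\Theta$ vanishes on a hypersurface wherever $0<a<1$. Boundary damping has been analyzed in detail in dimension one \cite{CZ}, and uniform decay of the energy is studied in \cite{BLR}. The closest result in higher dimensions is the quantum Sabine law of Galkowski \cite{G}. For smooth, strictly convex domains it confines the eigenvalues near the real axis between the extreme values of the averaged losses along billiard trajectories, but it does not give their distribution. To our knowledge, it has remained open whether (\ref{eq:1.3}) gives the mean, or the typical, decay rate in a general domain.

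We first locate the eigenvalues.

\begin{Theorem}\label{T1}
There is $C>0$ such that $\tau_j\le C(|\lambda_j|+1)^{1/3}$ for all $j$. If $a<1$ on $\Gamma$, every eigenvalue satisfies $\im\lambda\le C(|\lambda|+1)^{1/3}$.
\end{Theorem}

For a ball and a constant $a>1$ there are infinitely many eigenvalues on the imaginary axis, which is the reason for counting in a sector. Parabolic regions for the exterior version of (\ref{eq:1.2}) were obtained in \cite{P}. Our main result is the following

\begin{Theorem}\label{T2}
Let $0<\epsilon\ll1$ and $c_d=|{\bf S}^{d-1}|/(d(2\pi)^d)$. Then
\begin{equation}\label{eq:1.4}
{\mc N}(r)=c_d|\Omega|r^d+O(r^{d-2/3+\epsilon}),
\end{equation}
and, uniformly in $r^{1/3+\epsilon}\le\ell\le r$,
\begin{equation}\label{eq:1.5}
\frac{1}{{\mc N}(r+\ell)-{\mc N}(r)}\sum_{r<\sigma_j\le r+\ell}\tau_j\longrightarrow\gamma_*,\quad r\to\infty.
\end{equation}
\end{Theorem}

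No assumption on the billiard dynamics is needed here. The dynamics determines how widely the individual rates can spread around their mean.

\begin{Theorem}\label{T3}
If the billiard flow in $\Omega$ is ergodic, then
$$\frac{1}{{\mc N}(r)}\sum_{\sigma_j\le r}|\tau_j-\gamma_*|\longrightarrow0,\quad r\to\infty.$$
\end{Theorem}

This applies, for instance, to Sinai's billiard \cite{Si} and to the stadium \cite{B}, with absorbing patches on the smooth parts of the walls. It is a special case of Theorem \ref{T5}, which gives an upper bound on the spread for arbitrary domains. We do not treat the case when (\ref{eq:1.1}) fails, and we do not claim that the exponents in Theorems \ref{T1} and \ref{T2} are optimal.

The main tool is an approximation of the semi-classical Dirichlet-to-Neumann (DN) map by a square root $\rho$, which is small near the glancing set $\{|\xi'|=1\}$. For arbitrary smooth boundaries such an approximation was proved by Vodev in \cite{V1} for $|\im\lambda|\ge|\lambda|^{1/2+\epsilon}$, and in \cite{V2} for $|\im\lambda|\ge|\lambda|^{1/3+\epsilon}$. We take from \cite{V2} its key idea: the true small parameter at glancing is $h/|\rho|^3$, $h=|\lambda|^{-1}$, and the error has to be measured against powers of $\rho$. These weights matter here because the zero set of $\Theta$ runs into the glancing set at the edge of an absorbing patch. In Section 2 we prove the form of the estimate that we need. In Section 3 we use it to compute a determinant at distance $|\lambda|^{1/3}$ from the real axis, and in Section 4 we convert this into Theorem \ref{T2}. Counting eigenvalues by means of a determinant controlled in an eigenvalue-free region follows \cite{S} and \cite{PV}. In Section 5 we use Weyl's inequalities for long time evolutions, as was done for damped quantum maps in \cite{NoS}, \cite{Sc}.

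\section{Approximation of the DN map in the glancing region}

By rounding off $\Gamma$ away from ${\rm supp}\,a$ we obtain a bounded open set $\wt\Omega$ with smooth boundary $\wt\Gamma$, which coincides with $\Omega$ near ${\rm supp}\,a$. We extend $a$ by zero to $\wt\Gamma$. On each component of $\wt\Gamma$ we then have either $a<1$ or $a>1$. Unless otherwise indicated, in Sections 2 and 3 norms and scalar products refer to $L^2(\wt\Gamma)$.

For $0<\arg\lambda\le\pi/2$ put
$$h=|\lambda|^{-1},\quad\theta=2\arg\lambda,\quad\zeta=h\lambda,\quad z=\zeta^2=e^{i\theta}.$$
The DN map is defined by $Nf=ih\partial_\nu u|_{\wt\Gamma}$, where $(h^2\Delta+z)u=0$ in $\wt\Omega$ and $u|_{\wt\Gamma}=f$. For $s\ge0$ let $\rho=\sqrt{z-s}$ be the root in the closed first quadrant, and set
$$m=\re(e^{-i\pi/4}\rho),\quad\Lambda=(1+s)^{1/2},\quad\beta=m/\Lambda.$$
We have
\begin{equation}\label{eq:2.1}
|\rho|/\sqrt2\le m\le|\rho|,\qquad c\theta^{1/2}\le\beta\le1,\qquad m\,\im\rho\ge c\theta\Lambda^2.
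\end{equation}
Indeed, $c\theta\Lambda^2\le|z-s|\le\Lambda^2$. The last inequality follows from $2\re\rho\,\im\rho=\sin\theta$ if $s\le2$ and $\theta\le\pi/2$. In the remaining cases $\im\rho\ge|\rho|/\sqrt2\ge c\Lambda$. We use the same letters for the corresponding functions of the operator $L=-h^2\Delta_{\wt\Gamma}$.

\begin{prop}\label{P21}
There is $C_0>0$ such that for $\theta\ge C_0h^{2/3}$ we have
\begin{equation}\label{eq:2.2}
\|\beta^{1/2}(N-\rho)\beta^{1/2}\|\lesssim h\theta^{-1/2}.
\end{equation}
\end{prop}

This is a counterpart of Proposition 3.4 of \cite{V2}. Since the refraction index is constant, we can replace the Fourier integral operators used there by the functional calculus, combined with the classical factorization of the Laplacian near the boundary (see \cite{LU}).

Let $t\in[0,t_0]$ be the distance to $\wt\Gamma$, and let $\jmath(t,x')dtdx'$ be the volume element, $\jmath(0,\cdot)=1$. Let $\Delta_t$ be the Laplacian of the parallel hypersurface. The operators $L(t)=-h^2\jmath^{1/2}\Delta_t\jmath^{-1/2}$ are self-adjoint and non-negative on $L^2(\wt\Gamma)$, and $L(0)=L$. Until the end of the proof of Proposition \ref{P21}, $\rho,m,\Lambda,\beta$ are functions of $L(t)$, and a prime denotes $\partial_t$. With ${\mc D}_t=-ih\partial_t$, the function $v=\jmath^{1/2}u$ satisfies
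\begin{equation}\label{eq:2.3}
{\mc D}_t^2v=(\rho^2-h^2V)v,\qquad Nf={\mc D}_tv(0)+O(h)f,
\end{equation}
where $V$ is a smooth function independent of $\lambda$.

We write $B\in{\mc O}_k(\kappa)$ if $\|\Lambda^{p-k}B\Lambda^{-p}\|\le C_p\kappa$ for all real $p$, uniformly in $t,h,\theta$. By ellipticity $L',L''\in{\mc O}_2(1)$, and by (\ref{eq:2.1}), $\beta^{-1}\in{\mc O}_0(\theta^{-1/2})$. Let ${\mc S}(B)$ be the solution $X$ of
$$\rho X+X\rho=B.$$
It is unique, since no two eigenvalues of $\rho$ add up to zero. For fixed $h$ and $\theta$, the operators $\rho$ form a smooth family of elliptic pseudodifferential operators \cite{Se}. Hence the solutions of such equations below are smooth in $t$ as well.

\begin{lemma}\label{L22}
If $B\in{\mc O}_k(\kappa)$, then $\beta^{1/2}{\mc S}(B)\beta^{1/2}\in{\mc O}_{k-1}(\kappa)$. Moreover, with $X={\mc S}(\rho')$ and $Z=X^2-X'-V$, we have
\begin{equation}\label{eq:2.4}
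\|\Lambda^{-1}m'\Lambda^{-1}\|\lesssim\theta^{-1/2},\qquad\|\beta X\beta\|\lesssim1,\qquad\|\beta Z\beta\|\lesssim\theta^{-1}.
\end{equation}
\end{lemma}

{\it Proof.} Let $\omega=e^{-i\pi/4}$. For bounded $B$ we have
$${\mc S}(B)=\omega\int_0^\infty e^{-s\omega\rho}Be^{-s\omega\rho}ds,\qquad\int_0^\infty\|m^{1/2}e^{-s\omega\rho}f\|^2ds=\frac12\|f\|^2.$$
Thus $\|m^{1/2}{\mc S}(B)m^{1/2}\|\le\|B\|/2$. The map ${\mc S}$ commutes with left and right multiplication by functions of $L(t)$, so the first assertion follows.

Differentiating $\rho^2=z-L$ and $\rho X+X\rho=\rho'$ gives
$$\rho'=-{\mc S}(L'),\quad\rho''=-{\mc S}(L''+2\rho'^2),\quad X'={\mc S}(\rho''-\rho'X-X\rho').$$
We obtain successively
$$\beta^{1/2}\rho'\beta^{1/2}\in{\mc O}_1(1),\quad\rho'\in{\mc O}_1(\theta^{-1/2}),\quad\beta X\beta\in{\mc O}_0(1),\quad\beta^{1/2}\rho''\beta^{1/2}\in{\mc O}_1(\theta^{-1}).$$
Furthermore,
$$\beta^{1/2}\rho'X\beta^{1/2}=(\beta^{1/2}\rho'\beta^{1/2})\beta^{-3/2}(\beta X\beta)\beta^{-1/2}\in{\mc O}_1(\theta^{-1}),$$
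and the same bound holds for $X\rho'$. Hence $\beta X'\beta\in{\mc O}_0(\theta^{-1})$. Since $\beta X^2\beta=(\beta X\beta)\beta^{-2}(\beta X\beta)$ and $m'=\re(\omega\rho')$, we get (\ref{eq:2.4}).
\eproof

{\it Proof of Proposition \ref{P21}.} Let $f$ be smooth and put $w={\mc D}_tv-(\rho+ihX)v$. By (\ref{eq:2.3}) and the definition of $X$,
$$hv'=(i\rho-hX)v+iw,\qquad hw'=-(i\rho-hX)w+ih^2Zv.$$
Set
$$E_1=\langle m^{-1}v,v\rangle,\quad E_2=\langle mw,w\rangle,\quad{\sf v}=\|\beta^{-1}v\|,\quad{\sf w}=\|\Lambda w\|.$$
By (\ref{eq:2.1}) we have $\langle m^{-1}\im\rho\,v,v\rangle\ge c\theta{\sf v}^2$ and $\langle m\,\im\rho\,w,w\rangle\ge c\theta{\sf w}^2$. By (\ref{eq:2.4}),
$$|\langle m^{-1}Xv,v\rangle|+|\langle(m^{-1})'v,v\rangle|\lesssim\theta^{-1/2}{\sf v}^2,\qquad|\langle m^{-1}w,v\rangle|\le{\sf v}{\sf w},$$
$$|\langle mXw,w\rangle|+|\langle m'w,w\rangle|\lesssim\theta^{-1/2}{\sf w}^2,\qquad|\langle mZv,w\rangle|\lesssim\theta^{-1}{\sf v}{\sf w}.$$
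Since $h\theta^{-1/2}\le C_0^{-3/2}\theta$, for large $C_0$ it follows that
$$hE_1'\le-c\theta{\sf v}^2+C\theta^{-1}{\sf w}^2,\qquad hE_2'\ge c\theta{\sf w}^2-Ch^4\theta^{-3}{\sf v}^2.$$
Put $\kappa=(C/c)h^4\theta^{-4}$. Then $\kappa\theta^{-2}\lesssim C_0^{-6}$, so $E_2-\kappa E_1$ is non-decreasing if $C_0$ is large enough. Hence
\begin{equation}\label{eq:2.5}
E_2(0)\le\kappa E_1(0)+E_2(t_0).
\end{equation}

To bound the last term, note that $\|u\|_{L^2(\wt\Omega)}\le h^{-C}\|f\|$, by Green's formula and the $H^2$ estimate for the Dirichlet resolvent. If $\chi\in C_0^\infty(\wt\Omega)$, then $\chi u=(h^2\Delta+z)^{-1}[h^2\Delta,\chi]u$, with the resolvent taken in ${\bf R}^d$. This gains one semi-classical derivative and a factor $O(h/\theta)=O(h^{1/3})$. Iterating with nested cut-offs, we find that $u$ and its derivatives are $O(h^\infty)\|f\|$ on compact subsets of $\wt\Omega$. Thus $E_2(t_0)=O(h^\infty)\|f\|^2$.

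Since $\beta\le m$, (\ref{eq:2.5}) gives $\|\beta^{1/2}w(0)\|\lesssim h^2\theta^{-2}\|\beta^{-1/2}f\|$. Finally,
$$(N-\rho)f=w(0)+ihXf+O(h)f,\qquad\|\beta^{1/2}X\beta^{1/2}\|\lesssim\theta^{-1/2},\qquad h^2\theta^{-2}\le h\theta^{-1/2},$$
which proves (\ref{eq:2.2}).
\eproof

From now on $t=0$. We deduce the following

\begin{lemma}\label{L23}
Let $\theta\ge C_0h^{2/3}$ with $C_0$ large enough. Then $\|\beta^{1/2}N^{-1}\beta^{1/2}\|\le2$. If in addition $\theta\le\pi/2$, or if $a<1$ everywhere, then $N-\zeta a:H^1\to L^2$ is invertible and
$$\|(N-\zeta a)^{-1}\|\lesssim\theta^{-1}.$$
\end{lemma}

{\it Proof.} By (\ref{eq:2.2}), $\beta^{-1/2}N\beta^{-1/2}=\rho\beta^{-1}+O(h\theta^{-3/2})$. Since $|\rho|\beta^{-1}\ge1$, the first assertion follows.

The function $s\mapsto\im\rho$ is increasing, so $\im\rho\ge\im\zeta$. On a component of $\wt\Gamma$ where $a\le a_0<1$ we therefore have
$$\im(\rho-\zeta a)\ge(1-a_0)\im\rho.$$
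On a component where $a\ge a_1>1$, let $b=\overline\zeta\rho$. If $\theta\le\pi/2$, then $\re b^2\le1$ and $b$ lies in the first quadrant. Hence $\re b\le1+\im b$ and $\im\rho\le2\im b+\theta$. With $\kappa=\overline\zeta(1-i\theta/4)$ we get
$$\im\big(\kappa(\rho-\zeta a)\big)\ge(1-\theta/4)\im b+(a_1-1)\theta/4\ge c\,\im\rho.$$
Put $\kappa=1$ on the components of the first type. Then $\kappa$ commutes with $L$. Since $\im\rho\ge c\theta\beta^{-1}$, (\ref{eq:2.2}) yields
$$\im\langle\kappa(N-\zeta a)f,f\rangle\ge(c\theta-Ch\theta^{-1/2})\|\beta^{-1/2}f\|^2\ge c'\theta\|f\|^2.$$
The operator $N-\zeta a$ is Fredholm of index zero, so the lemma follows.
\eproof

\section{Asymptotics of the perturbation determinant}

Let $A\ge0$ be the Neumann Laplacian in $\Omega$ and let $\mu_j^2$, $\mu_j\ge0$, be its eigenvalues. By \cite{NS}, for every $\epsilon>0$,
\begin{equation}\label{eq:3.1}
\#\{j:\mu_j\le r\}=c_d|\Omega|r^d+O(r^{d-1+\epsilon}).
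\end{equation}
Put $\alpha=\sqrt a$ and define $T:H^1(\Omega)\to L^2(\wt\Gamma)$ by $Tu=\alpha u|_\Gamma$. The weak form of (\ref{eq:1.2}) is $P(\lambda)u=0$, where
$$P(\lambda)=A-\lambda^2+i\lambda T^*T:H^1(\Omega)\to H^1(\Omega)^*.$$
The multiplicity of an eigenvalue $\lambda\ne0$ equals its multiplicity as a characteristic value of the pencil $P$ (see \cite{Ma}). For non-real $\lambda$, $P(\lambda)$ is invertible if and only if $I+K(\lambda)$ is, where
$$K(\lambda)=i\lambda T(A-\lambda^2)^{-1}T^*.$$
The identity $2\lambda(\mu^2-\lambda^2)^{-1}=(\mu-\lambda)^{-1}-(\mu+\lambda)^{-1}$ shows that
\begin{equation}\label{eq:3.2}
K(\overline\lambda)=-K(\lambda)^*,\qquad\re K(\lambda)\le0\quad\mbox{for}\quad\im\lambda>0.
\end{equation}

\begin{lemma}\label{L31}
Under the conditions of the second assertion of Lemma \ref{L23}, $I+K$ is invertible and, in norm,
\begin{equation}\label{eq:3.3}
K=-\zeta\alpha N^{-1}\alpha+O(h^\infty),\qquad(I+K)^{-1}=I+\zeta\alpha(N-\zeta a)^{-1}\alpha+O(h^\infty).
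\end{equation}
\end{lemma}

{\it Proof.} If $\Omega=\wt\Omega$, both identities are exact. In general, let $u$ solve $(\Delta+\lambda^2)u=0$ in $\wt\Omega$, $\partial_\nu u=\alpha g$. Equip $H^1$ with the semi-classical norm. In either domain the Neumann resolvent $(h^2A-z)^{-1}$ is $O(\theta^{-1})$ from $(H^1)^*$ to $H^1$, while the commutator of $h^2A$ with a smooth function is $O(h)$ from $H^1$ to $(H^1)^*$. Using nested cut-offs as above, we get $u=O(h^\infty)\|g\|$ in $H^1$ outside any neighbourhood of ${\rm supp}\,a$. Let $\chi=1$ near ${\rm supp}\,a$ be supported where the two domains coincide. Then $(A-\lambda^2)\chi u=T^*g+O(h^\infty)\|g\|$ in $\Omega$, which gives the first identity. The second one follows from it and Lemma \ref{L23}.
\eproof

Since $\im\lambda=h^{-1}\sin(\theta/2)$, this lemma proves Theorem \ref{T1}.

Let now $R\gg1$, $\lambda=\sigma+i\tau$, and
$$W=\{R/2<\sigma<3R,\ |\tau|<\delta R\},\qquad W_0=\{2R/3\le\sigma\le5R/2,\ |\tau|\le\delta R/4\},$$
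where $0<\delta\le1/4$ will be small and fixed. Set
$$Y=C_1R^{1/3},\qquad M=R^{d-1+\epsilon/4},$$
with $C_1$ so large that Lemma \ref{L31} applies in $W\cap\{\tau\ge Y\}$. Let $\Pi={\bf 1}_{[0,16R^2]}(A)$ and
$$\wt K(\lambda)=i\lambda T(A-\lambda^2)^{-1}(I-\Pi)T^*.$$
The trace inequality gives $\|T(A+R^2)^{-1/2}\|^2\lesssim R^{-1}$. Hence $\wt K$ is holomorphic in $W$, with $\|\wt K\|\lesssim1$ and $\|\partial_\lambda\wt K\|\lesssim R^{-1}$. It is skew-adjoint for real $\lambda$, so $\|(I\pm\wt K)^{-1}\|\le2$ in $W$ if $\delta$ is small. The operator $K-\wt K$ has rank $O(R^d)$, and we define
$$D(\lambda)=\det\big((I+\wt K)^{-1}(I+K)\big),\qquad U=\log|D|.$$
On the range of $\Pi$ we have
\begin{equation}\label{eq:3.4}
D_1(\lambda):=\det\big(A-\lambda^2+i\lambda\Pi T^*(I+\wt K)^{-1}T\Pi\big)=D(\lambda)\prod_{\mu_j\le4R}(\mu_j^2-\lambda^2).
\end{equation}
The matrix in (\ref{eq:3.4}) is the Schur complement of $P(\lambda)$ with respect to the splitting defined by $\Pi$. Thus the zeros of the holomorphic function $D_1$ are the $\lambda_j$, with the correct multiplicities \cite{GS}, and
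\begin{equation}\label{eq:3.5}
\frac{1}{2\pi}\Delta U=\sum_j\delta_{\lambda_j}-\sum_j\delta_{\mu_j}\quad\mbox{in}\quad W.
\end{equation}
We denote by $s_j(B)$ the singular values of an operator $B$.

\begin{lemma}\label{L32}
We have $s_j(T\Pi)=O(R^{-\infty})$ for $j\ge M$, and
\begin{equation}\label{eq:3.6}
|U(\lambda)|\lesssim M\log R\quad\mbox{for}\quad\lambda\in W,\quad\tau\ge Y\ \mbox{ or }\ \tau\le-1.
\end{equation}
Moreover, $\|U\|_{L^1(W_0)}$ and the number of $\lambda_j\in W_0$ are $O(R^C)$ for some $C$.
\end{lemma}

{\it Proof.} If $u\in{\rm Ran}\,\Pi$, elliptic regularity bounds the $H^{2k}$ norm of $u$ near ${\rm supp}\,a$ by $C_kR^{2k}\|u\|_{L^2(\Omega)}$. Hence $s_j(T\Pi)\le C_kR^{2k}j^{-(2k-1)/(d-1)}$ for all $k\ge1$, which gives the first assertion.

For $\lambda$ as in (\ref{eq:3.6}), $\|(I+K)^{-1}\|$ is polynomially bounded in $R$, by (\ref{eq:3.2}) and Lemma \ref{L31}. Therefore both $D$ and $1/D$ are of the form $\det(I+B)$, where $B$ has rank $O(R^d)$, $\|B\|\le R^C$ and $s_j(B)=O(R^{-\infty})$ for $j\ge M$. This implies (\ref{eq:3.6}).

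Finally, $\log|D_1|\le CR^d\log R$ in $W$ by (\ref{eq:3.4}), and $\log|D_1|\ge-CM\log R$ on the line $\tau=-1$. The last assertion follows from the sub-mean inequality and Jensen's formula on discs of radius $\delta R/2$ centered on this line.
\eproof

The main result of this section is the following

\begin{prop}\label{P33}
Uniformly for $\lambda\in W$ with $Y\le\tau\le2Y$, we have
\begin{equation}\label{eq:3.7}
U(\lambda)-U(\overline\lambda)=-(\sigma/2\pi)^{d-1}\,{\mc I}+o(R^{d-1}).
\end{equation}
\end{prop}

In the rest of the section $\lambda$ is as in the proposition, so that $h\asymp R^{-1}$ and $\theta\asymp h^{2/3}$. Introduce the reflection operator
$${\mc R}=(I+K)(I-K)^{-1},$$
which is a contraction by (\ref{eq:3.2}). For $p>0$ let $n(p)$ be the maximal dimension of a subspace on which $\|{\mc R}g\|<e^{-p}\|g\|$, $g\neq0$. Equivalently, it is the negative index of the quadratic form
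\begin{equation}\label{eq:3.8}
\|(I+K)g\|^2-e^{-2p}\|(I-K)g\|^2.
\end{equation}

\begin{lemma}\label{L34}
There is $C>0$ such that:

{\rm (i)} $n(p)\le Ch^{1-d}$ for $p\ge Ch^{1/6}$;

{\rm (ii)} for fixed $p>0$, $(2\pi h)^{d-1}n(p)\to{\rm Vol}\{(x',\xi')\in B^*\Gamma:|\Theta|<e^{-p}\}$ as $h\to0$;

{\rm (iii)} $n(p)\le C(e^{-p}+h^{1/3})h^{1-d}$ for $p\ge C$, and $n(p)=0$ for $p\ge\log(C/h)$.
\end{lemma}

{\it Proof.} Let $\chi(s)$ be a smooth function with $0\le\chi\le1$, vanishing near $s=1$ and equal to $1$ for large $s$. Let $b(s)=\sqrt{1-s}$, with $b=i\sqrt{s-1}$ for $s>1$. We write
$$(N^{-1}-\rho^{-1})\chi(L)=(N^{-1}\beta^{-1/2})\big(\beta^{1/2}(\rho-N)\beta^{1/2}\big)\big(\beta^{-1/2}\rho^{-1}\chi(L)\big).$$
By Lemma \ref{L23} and (\ref{eq:2.2}) the three factors are $O(\theta^{-3/4})$, $O(h\theta^{-1/2})$ and $O_\chi(1)$. The product is therefore $O_\chi(h^{1/6})$. Also, $\zeta\chi/\rho=\chi/b+O_\chi(\theta)$. Hence (\ref{eq:3.3}) gives
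\begin{equation}\label{eq:3.9}
K=K_\chi+F_\chi+O_\chi(h^{1/6}),\qquad K_\chi=-\alpha(\chi/b)(L)\alpha,
\end{equation}
where ${\rm rank}\,F_\chi\le{\rm rank}\,(1-\chi(L))$.

To prove (i), take $\chi$ supported in $s>1$. Then $K_\chi$ is skew-adjoint, so
$$\|(I+K_\chi)g\|=\|(I-K_\chi)g\|\ge\|g\|.$$
Thus the form (\ref{eq:3.8}) is non-negative on ${\rm Ker}\,F_\chi$ if $p\ge Ch^{1/6}$, and ${\rm rank}\,F_\chi\lesssim h^{1-d}$.

To prove (ii), take $\chi=1$ for $|s-1|\ge\eta$. Then ${\rm rank}\,F_\chi\le C\eta h^{1-d}$ for small $h$. The functions $\alpha$ and $\chi/b$ are uniform limits of smooth compactly supported ones. So, up to an arbitrarily small error in norm, $K_\chi$ is an $h$-pseudodifferential operator with a compactly supported symbol uniformly close to $-a(\chi/b)(|\xi'|^2)$. We apply the semi-classical Weyl law to the form (\ref{eq:3.8}) with $K$ replaced by $K_\chi$. Outside the set $||\xi'|^2-1|<\eta$, which has volume $O(\eta)$, its symbol is negative exactly where $|\xi'|<1$ and $|\Theta|<e^{-p}$. The level set $|\Theta|=e^{-p}$ has measure zero. Letting $h\to0$ and then $\eta\to0$ we get (ii).

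We turn to (iii). By (\ref{eq:3.3}),
$${\mc R}^{-1}=I+2\zeta\alpha(N-\zeta a)^{-1}\alpha+O(h^\infty).$$
Hence $\|{\mc R}^{-1}\|\lesssim\theta^{-1}$, which gives the second statement. For large $p$ it also shows that there is a subspace of $H^1(\wt\Gamma)$ of dimension $n(p)$ on which $\|(N-\zeta a)f\|\lesssim e^{-p}\|f\|$. By (\ref{eq:2.2}), $\|N-\rho\|\lesssim h/\theta\lesssim h^{1/3}$. So on this subspace
$$\|(\rho-\zeta a)f\|\lesssim\eta\|f\|,\qquad\eta:=e^{-p}+h^{1/3}.$$
Let $H=L+a^2-1$. We have
$$(\rho+\zeta a)(\rho-\zeta a)=-H+(z-1)(1-a^2)-\zeta[\rho,a].$$
Here $[\rho,a]=-{\mc S}([L,a])$ and $[L,a]\in{\mc O}_1(h)$, so $\|[\rho,a]\|\lesssim h\theta^{-1/2}$ by Lemma \ref{L22}. Since $\Lambda^{-1}(\rho+\zeta a)$ is bounded and $H+2\ge\Lambda^2$, we obtain
$$\|(H+2)^{-1/2}Hf\|\le\|\Lambda^{-1}Hf\|\lesssim\eta\|f\|.$$
By the min-max principle, for small $\eta$ the number $n(p)$ is at most the number of eigenvalues of $H$ in $[-C\eta,C\eta]$. By (\ref{eq:1.1}), zero is not a critical value of $|\xi'|^2+a^2-1$. The Weyl law with sharp remainder (\cite{DS}, Chapter 10) then bounds this number by $O(\eta h^{1-d})$.
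\eproof

{\it Proof of Proposition \ref{P33}.} Put $\wt{\mc R}=(I+\wt K)(I-\wt K)^{-1}$ and ${\mc Q}={\mc R}\wt{\mc R}^{-1}$. By (\ref{eq:3.2}) and the same symmetry for $\wt K$,
$$U(\lambda)-U(\overline\lambda)=\log|\det{\mc Q}|.$$
This is the sum of the logarithms of the eigenvalues of $|{\mc Q}|$ different from $1$, and there are $O(R^d)$ of them. Since
$${\mc R}-\wt{\mc R}=2(I-K)^{-1}(K-\wt K)(I-\wt K)^{-1},$$
Lemma \ref{L32} shows that all but $O(M)$ of these eigenvalues are $1+O(R^{-\infty})$.

The operator $\wt{\mc R}(\lambda)$ is within $O(\theta)$ of the unitary operator $\wt{\mc R}(\sigma)$. Hence $\|{\mc Q}\|\le1+O(\theta)$, and the number of eigenvalues of $|{\mc Q}|$ below $e^{-p}$ lies between $n(p+C\theta)$ and $n(p-C\theta)$. Taking $p_0=C'h^{1/6}$ with $C'$ large, we conclude that
$$\log|\det{\mc Q}|=-\int_{p_0}^\infty n(p)dp+O(Mp_0).$$
The error is $o(R^{d-1})$, since $\epsilon$ is small. By Lemma \ref{L34}, $(2\pi h)^{d-1}\int_{p_0}^\infty n(p)dp$ converges to
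$$\int_0^\infty{\rm Vol}\{|\Theta|<e^{-p}\}dp={\mc I}.$$
As $h\sigma\to1$, this proves (\ref{eq:3.7}).
\eproof

\section{The Weyl law and the mean decay rate}

In this section we prove Theorem \ref{T2}. Let $\ell_0:=R^{1/3+\epsilon}\le\ell\le R$. We say that a real function $\varphi\in C_0^\infty({\bf R})$ has scale $\ell$ if it is supported in an interval ${\mc J}\subset[2R/3,5R/2]$ of length at most $4\ell$ and $|\varphi^{(k)}|\le C_k\ell^{-k}$ for all $k$. For $p=0,1$ put
$$m_p({\mc J})=\sum_{\sigma_j\in{\mc J}}\tau_j^p.$$
By Theorem \ref{T1} we may assume that $0\le\tau_j\le Y$ for all $j$ occurring in such sums.

\begin{lemma}\label{L41}
If $\varphi$ has scale $\ell$, then
\begin{equation}\label{eq:4.1}
\sum_j\varphi(\sigma_j)=\sum_j\varphi(\mu_j)+O(R^{d-1+\epsilon})+O\big(Y^2\ell^{-2}m_0({\mc J})\big),
\end{equation}
\begin{equation}\label{eq:4.2}
\sum_j\tau_j\varphi(\sigma_j)=\frac{{\mc I}}{(2\pi)^d}\int\varphi(\sigma)\sigma^{d-1}d\sigma+o(\ell R^{d-1})+O\big(Y^2\ell^{-2}m_1({\mc J})\big).
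\end{equation}
\end{lemma}

{\it Proof.} Let $\chi\in C_0^\infty(-2,2)$ be even and equal to $1$ on $[-1,1]$. Put $Y_0=\ell R^{-\epsilon/2}\ge Y$ and $Y_1=Y$. We test (\ref{eq:3.5}) against the almost harmonic functions
$$\Phi_p(\sigma,\tau)=\chi(\tau/Y_p)\sum_{k=0}^{k_0}\frac{(-1)^k\varphi^{(2k)}(\sigma)\tau^{2k+p}}{(2k+p)!},\quad p=0,1,$$
which are supported in $W_0$. We have
$$\Phi_p(\lambda_j)=\tau_j^p\big(\varphi(\sigma_j)+O(Y^2\ell^{-2})\big),\qquad\Phi_0(\mu_j)=\varphi(\mu_j),\qquad\Phi_1(\mu_j)=0.$$
For $|\tau|\le Y_p$ the sum defining $\Delta\Phi_p$ telescopes, and $\Delta\Phi_p=O(R^{-\epsilon k_0})$. By Lemma \ref{L32} this region contributes $O(1)$ to $\int U\Delta\Phi_p$, provided $k_0$ is large.

For $Y_0\le|\tau|\le2Y_0$ we have $\Delta\Phi_0=O(Y_0^{-2})$. By (\ref{eq:3.6}) this region contributes $O(\ell Y_0^{-1}M\log R)=O(R^{d-1+\epsilon})$, which proves (\ref{eq:4.1}).

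For $Y\le|\tau|\le2Y$ we have
$$\Delta\Phi_1=\varphi(\sigma)\partial_\tau^2\big(\tau\chi(\tau/Y)\big)+O(Y\ell^{-2}).$$
The error term contributes $O(Y^2\ell^{-1}M\log R)=o(\ell R^{d-1})$. The main term is odd in $\tau$, so it is integrated over $\tau>0$ against $U(\lambda)-U(\overline\lambda)$. The function $\partial_\tau^2(\tau\chi(\tau/Y))$ is bounded in $L^1(0,\infty)$ and has integral $-1$ there. Thus (\ref{eq:4.2}) follows from (\ref{eq:3.7}).
\eproof

\begin{lemma}\label{L42}
If ${\mc J}\subset[3R/4,9R/4]$ is an interval of length $|{\mc J}|\ge\ell_0$, then $m_p({\mc J})\lesssim|{\mc J}|R^{d-1}$, $p=0,1$.
\end{lemma}

{\it Proof.} Let ${\mc J}_k$ be the interval of radius $2^k\ell_0$ with a given center in $[3R/4,9R/4]$. Apply Lemma \ref{L41} with $\varphi\ge0$ equal to $1$ on ${\mc J}_k$ and supported in ${\mc J}_{k+1}$. Using (\ref{eq:3.1}) we get, for fixed $k$,
$$m_p({\mc J}_k)\le C_k\ell_0R^{d-1}+C_kR^{-2\epsilon}m_p({\mc J}_{k+1}).$$
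By Lemma \ref{L32}, $m_p({\mc J}_k)=O(R^C)$ with $C$ independent of $k$. So finitely many iterations give $m_p({\mc J}_0)\lesssim\ell_0R^{d-1}$. It remains to cover ${\mc J}$ by such intervals.
\eproof

{\it Proof of Theorem \ref{T2}.} Let $R\le r\le2R$. A partition of unity which is dyadic towards the endpoints gives a sum of $O(\log R)$ functions, of various scales $\ell\ge\ell_0$, which is supported in $[R,r]$, takes values in $[0,1]$, and equals $1$ at distance $\ge C\ell_0$ from the endpoints. By Lemma \ref{L42}, the last term in (\ref{eq:4.1}) is $O(YR^{d-1})$ for each of these functions. The neighbourhoods of the endpoints contain $O(\ell_0R^{d-1})$ of the numbers $\sigma_j$ and $\mu_j$. Hence
$${\mc N}(r)-{\mc N}(R)=\#\{j:R<\mu_j\le r\}+O(R^{d-2/3+\epsilon}).$$
Summing over dyadic values of $R$ and using (\ref{eq:3.1}) we obtain (\ref{eq:1.4}).

Now take $R=r$. We bound the characteristic function of $(r,r+\ell]$ from above and below by functions $\varphi_\pm((\sigma-r)/\ell)$, where $\varphi_\pm$ are fixed smooth approximations of ${\bf 1}_{[0,1]}$. Since $\tau_j\ge0$, (\ref{eq:4.2}) and Lemma \ref{L42} give
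$$\sum_{r<\sigma_j\le r+\ell}\tau_j=\frac{{\mc I}+o(1)}{d(2\pi)^d}\big((r+\ell)^d-r^d\big).$$
By (\ref{eq:1.4}) with $\epsilon/2$ in place of $\epsilon$,
$${\mc N}(r+\ell)-{\mc N}(r)=(c_d|\Omega|+o(1))\big((r+\ell)^d-r^d\big).$$
Dividing, we get (\ref{eq:1.5}).
\eproof

\section{Applications to the distribution of the decay rates}

Let ${\bf m}$ be the normalized Liouville measure on $S^*\Omega=\Omega\times{\bf S}^{d-1}$. Given $t>0$, let ${\mc V}_t\subset S^*\Omega$ be the open set of points whose billiard trajectory lies in $\Omega$ at time $t$ and meets $\Gamma$ before that time only finitely often, transversally and at smooth points. This set has full measure, and the flow preserves ${\bf m}$ (\cite{CFS}, Chapter 6). On ${\mc V}_t$ define
$$\gamma_t=\frac1t\sum\log\frac{1}{|\Theta|},$$
where the sum is over the reflections up to time $t$. The flux of the Liouville measure through $\Gamma$ is $dx'd\xi'$, so $\int\gamma_t\,d{\bf m}=\gamma_*$. By Birkhoff's theorem, $\gamma_t$ converges almost everywhere and in $L^1$ to a flow invariant function $\gamma_\infty$ with mean $\gamma_*$. We have the following

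\begin{Theorem}\label{T5}
For every convex Lipschitz function $F$ on $[0,\infty)$,
\begin{equation}\label{eq:5.1}
\limsup_{r\to\infty}\frac{1}{{\mc N}(r)}\sum_{\sigma_j\le r}F(\tau_j)\le\int_{S^*\Omega}F(\gamma_\infty)\,d{\bf m}.
\end{equation}
\end{Theorem}

If the flow is ergodic, then $\gamma_\infty=\gamma_*$, and the choice $F(\tau)=|\tau-\gamma_*|$ gives Theorem \ref{T3}. In general we may take for $F$ the distance to the interval $[{\rm ess\,inf}\,\gamma_\infty,{\rm ess\,sup}\,\gamma_\infty]$. It follows that all but $o(r^d)$ of the $\tau_j$ with $\sigma_j\le r$ lie in any given neighbourhood of this interval. This is the analogue for boundary damping of the corresponding theorem in \cite{S}.

We work in the energy space ${\mc H}=(H^1(\Omega)/{\bf C})\times L^2(\Omega)$, with norm $\|v\|^2=\int|\nabla v_0|^2+|v_1|^2$. The operator ${\mc G}v=(v_1,\Delta v_0)$, with the boundary condition $\partial_\nu v_0+av_1=0$, satisfies
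\begin{equation}\label{eq:5.2}
\re\langle{\mc G}v,v\rangle=-\int_\Gamma a|v_1|^2
\end{equation}
and generates a contraction semigroup $S(t)$. Let ${\mc G}_0$ be the skew-adjoint operator corresponding to $a=0$. Let $\phi_j$ be the normalized Neumann eigenfunctions. Define $J:L^2(\Omega)\to{\mc H}$ by
$$J\phi_j=2^{-1/2}(-i\mu_j^{-1}\phi_j,\phi_j)\quad\mbox{if}\quad\mu_j>0,\qquad J\phi_j=(0,\phi_j)\quad\mbox{if}\quad\mu_j=0.$$
This is an isometry onto the non-negative spectral subspace of $-i{\mc G}_0$, and ${\mc G}_0J=iJ\sqrt A$.

Put $h=1/r$ and $\Pi_h={\bf 1}_{[0,1]}(h^2A)$, and fix $\kappa>0$. Let $E\subset{\mc H}$ be the sum of the root spaces of the eigenvalues $i\lambda_j$ with $\sigma_j\le r$ and $\tau_j\le\kappa$, and let $\Pi_E$ be the orthogonal projection onto $E$. Then $\dim E\lesssim h^{-d}$. Although ${\mc G}$ is not normal, $E$ is localized in frequency in the following sense.

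\begin{lemma}\label{L52}
In the Hilbert-Schmidt norm, $\|(I-J\Pi_hJ^*)\Pi_E\|_{HS}^2=o(h^{-d})$.
\end{lemma}

{\it Proof.} Let ${\mc C}=2(I-h{\mc G})^{-1}-I$, and define ${\mc C}_0$ in the same way with ${\mc G}_0$. Given $e\in{\mc H}$, put $v=(I-h{\mc G})^{-1}e$ and $w=v-(I-h{\mc G}_0)^{-1}e$. By (\ref{eq:5.2}),
$$\|e\|^2-\|{\mc C}e\|^2=4h\int_\Gamma a|v_1|^2.$$
We have $\nabla w_0=h\nabla w_1$, $w_1=h\Delta w_0$ and $\partial_\nu w_0=-av_1$. Green's formula and the trace inequality give
$$\|w\|^2=-h\int_\Gamma av_1\overline w_1\lesssim h^{1/2}\|av_1\|_{L^2(\Gamma)}\|w\|.$$
Therefore
\begin{equation}\label{eq:5.3}
\|({\mc C}-{\mc C}_0)e\|^2\lesssim\|e\|^2-\|{\mc C}e\|^2.
\end{equation}

Choose an orthonormal basis $e_j$ of $E$ in which ${\mc G}$ is triangular. Then
$$z_j:=\langle{\mc C}e_j,e_j\rangle=\frac{1+ih\lambda_j}{1-ih\lambda_j},\qquad1-|z_j|^2\le4h\kappa.$$
Since ${\mc C}$ is a contraction, both $\|({\mc C}-z_j)e_j\|^2$ and $1-\|{\mc C}e_j\|^2$ are at most $4h\kappa$. By (\ref{eq:5.3}), $\|({\mc C}_0-z_j)e_j\|^2=O(h)$. So, for fixed $\eta>0$, the component of $e_j$ in the spectral subspace of $-ih{\mc G}_0$ outside $[-\eta,1+\eta]$ has squared norm $O_\eta(h)$. By (\ref{eq:3.1}), the spectral subspace of $[-\eta,0)\cup(1,1+\eta]$ has dimension $O(\eta h^{-d})$ for small $h$. The quantity to be estimated is thus $O_\eta(h^{1-d})+O(\eta h^{-d})$, and $\eta$ is arbitrary.
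\eproof

We also need the propagation of waves along transversally reflected rays (see \cite{T}, and \cite{BLR} for the present boundary condition), in the following standard form. Let $q\in C_0^\infty(T^*\Omega\setminus0)$ be real, with $(x,-\xi/|\xi|)\in{\mc V}_t$ on its support. Let $Q={\rm Op}_h(q)$ have a kernel supported in a fixed compact subset of $\Omega\times\Omega$. Then, in norm,
\begin{equation}\label{eq:5.4}
(S(t)JQ)^*S(t)JQ={\rm Op}_h(q^2e^{-2t\gamma_t})+O(h).
\end{equation}
Here $\gamma_t$ is evaluated at $(x,-\xi/|\xi|)$, and $e^{-2t\gamma_t}=\prod\Theta^2$ is smooth on ${\rm supp}\,q$. Indeed, $S(t)JQ$ is given modulo $O(h^\infty)$ by the WKB construction. At a reflection with normal momentum $b=\sqrt{1-|\xi'|^2}>0$, the boundary condition relates the leading incoming and outgoing amplitudes by $(b+a)u_{\rm out}=(b-a)u_{\rm in}$. Since $b+a>0$, the outgoing amplitude can be determined to all orders.

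\vskip 5pt
{\it Proof of Theorem \ref{T5}.} Fix $t,\eta>0$. Choose $q$ as above, supported in $|\xi|<1$, with $0\le q\le1$ and $\int_{|\xi|<1}(1-q)^2dxd\xi\le\eta^2$. We have $\Pi_hQ=Q+O(h^\infty)$ in trace norm. Hence, by (\ref{eq:3.1}),
$$\|(I-Q)\Pi_h\|_{HS}^2=(2\pi h)^{-d}\Big(\int_{|\xi|<1}(1-q)^2dxd\xi+o(1)\Big).$$
Together with Lemma \ref{L52} this gives, for small $h$,
$$\Pi_E=JQ\,(\Pi_hJ^*\Pi_E)+{\mc Z},\qquad\|{\mc Z}\|_{HS}\lesssim\eta h^{-d/2}.$$
The operator in brackets is a contraction. By Mirsky's inequality for singular values,
$$s_j(S(t)\Pi_E)\le s_j(S(t)JQ)+\varepsilon_j,\qquad\sum_{j\le\dim E}\varepsilon_j\le(\dim E)^{1/2}\|{\mc Z}\|_{HS}\lesssim\eta h^{-d}.$$

Let $g(s)=\log(1+e^{2t\kappa}s^2)$. This function is Lipschitz, and $g(e^x)$ is convex and increasing in $x$. The restriction of $S(t)$ to $E$ has the eigenvalues $e^{it\lambda_j}$, so Weyl's inequalities (\cite{GK}, Chapter II) give
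$$2t\sum_{\sigma_j\le r}(\kappa-\tau_j)_+\le\sum_{j\le\dim E}g\big(s_j(S(t)\Pi_E)\big).$$
By (\ref{eq:5.4}) and the semi-classical Weyl law, the right-hand side is at most
$$(2\pi h)^{-d}\Big(\int_{|\xi|<1}\log\big(1+e^{2t(\kappa-\gamma_t)}\big)dxd\xi+C_{t,\kappa}\eta+o(1)\Big).$$
We divide by $2t{\mc N}(r)$ and use (\ref{eq:1.4}) and the inequality $\log(1+e^x)\le x_++\log2$. Letting $r\to\infty$, then $\eta\to0$, and finally $t\to\infty$, we obtain (\ref{eq:5.1}) for $F(\tau)=(\kappa-\tau)_+$.

By Theorem \ref{T2}, summed over dyadic windows, for affine $F$ the limit in (\ref{eq:5.1}) exists and equality holds. Hence (\ref{eq:5.1}) also holds for
$$F(\tau)=(\tau-\kappa)_+=\tau-\kappa+(\kappa-\tau)_+.$$
Every convex Lipschitz function on $[0,\infty)$ is the sum of an affine function and an integral of the functions $(\tau-\kappa)_+$ against a finite positive measure in $\kappa$. The averages of $(\tau_j-\kappa)_+$ are bounded uniformly in $r$ and $\kappa$, again by Theorem \ref{T2}. The general case therefore follows from Fatou's lemma.
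\eproof

\end{document}
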